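\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1.05in]{geometry}

\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Proposition}{Proposition}
\newcommand{\bul}{\smallskip\noindent$\bullet$\,\,\,}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1.}\,\,\,}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Logarithmic stability of time-optimal reconstruction\\ by the BC-method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Omega$ be a compact Riemannian manifold with boundary $\Gamma$, and let $R^{2T}$ be the Neumann-to-Dirichlet operator of the equation
$$u_{tt}-\Delta u+qu=0$$
on a time interval of length $2T$. The boundary control method recovers from $R^{2T}$ the metric and the potential in the $T$-neighborhood of $\Gamma$. We prove that an error $\varepsilon$ in the data causes an error $O(|\log\varepsilon|^{-\alpha})$ in the whole of this neighborhood. No conditions are imposed on the geodesics, and the logarithm cannot be avoided.

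An estimate of the same form is proved for the local inverse acoustic scattering problem in $\mathbb R^3$ and for Gel'fand's inverse boundary spectral problem, where it replaces the known double logarithm. The main tool is a quantitative unique continuation theorem whose exponents degenerate only as a power of the distance to the limiting characteristic.
\end{abstract}

\section{Introduction}

\subsubsection*{About the paper}

The boundary control (BC-) method \cite{B97,BK} recovers the coefficients of a wave equation in exactly the region from which the waves have time to return. Belishev and Vakulenko \cite{BV} extended this {\it time-optimal} reconstruction to the three-dimensional scattering problem. We ask how errors in the data affect its result. Belishev \cite{B26} recently obtained a qualitative continuity statement and singled out the rate as an open question. Even with unlimited observation time, the best estimates known to us for general manifolds are double logarithmic \cite{BKL22,BILL}.

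We show that a single logarithm suffices, for the metric and the potential together, with no spare time. Up to the value of the exponent, this is the best possible.

\subsubsection*{Setups and results}

\bul Fix $n\ge2$, $\Lambda\ge2$, and a closed Riemannian manifold $\Gamma$ with volume element $d\Gamma$. A {\it medium} is a compact connected domain $\Omega$ with smooth boundary $\Gamma$ in a complete $n$-dimensional Riemannian manifold, together with a real potential $q$. We assume the following bounds.
\begin{itemize}
\item[--] The ambient curvature tensor, the second fundamental form of $\Gamma$, and their covariant derivatives up to order $6$ are bounded by $\Lambda$.
\item[--] The ambient injectivity radius and the width of a two-sided tubular neighborhood of $\Gamma$ are at least $1/\Lambda$.
\item[--] The metric induced on $\Gamma$ is $\Lambda$-bi-Lipschitz to the fixed one, $\operatorname{diam}\Omega\le\Lambda$, and $\|q\|_{W^1_\infty}\le\Lambda$.
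\end{itemize}
Here distances $d$ and balls $B_a(x)$ are taken in $\Omega$. Two media need not be homeomorphic. The positive constants $C,c,N,\alpha,\delta_0$ depend only on $n$ and $\Lambda$, and may change from line to line.

Consider the system
\begin{align}
&u_{tt}-\Delta u+qu=0 &&\text{in }\Omega\times(-T,T);\label{wave}\\
&u|_{t=-T}=u_t|_{t=-T}=0 &&\text{in }\Omega;\\
&\partial_\nu u\,dS=f\,d\Gamma &&\text{on }\Gamma\times(-T,T),\label{bc}
\end{align}
where $dS$ is the induced surface element. Its solution is denoted by $u^f$. The {\it response operator} is $R^{2T}f:=u^f|_{\Gamma\times(-T,T)}$. We measure it in the norm of operators from $H^1_0((-T,T);L_2(\Gamma))$ to $L_2(\Gamma\times(-T,T))$.

Put $\tau(x):=d(x,\Gamma)$ and $\Omega^T:=\{\tau<T\}$. The response operator depends only on the medium in $\Omega^T$, and the data cannot detect a shortcut through the rest of $\Omega$. Therefore we endow $\Omega^T$ with the distance
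$$d^T(x,x'):=\min\{d(x,x'),\ 2T-\tau(x)-\tau(x')\}.$$
It agrees with $d$ locally, and globally if $T\ge2\operatorname{diam}\Omega$.

\begin{Theorem}\label{T1}
There are $N$ and $\delta_0$ with the following property. Let $1/\Lambda\le T\le\Lambda$, $0<\delta\le\delta_0$, and let two media satisfy
$$\|R_1^{2T}-R_2^{2T}\|\le\exp(-\delta^{-N}).$$
Then there is a map $\Phi:\Omega_1^T\to\Omega_2^T$, equal to the identity on $\Gamma$ and having a $\delta$-dense image, such that
$$|d_2^T(\Phi x,\Phi x')-d_1^T(x,x')|\le\delta,\qquad |q_2(\Phi x)-q_1(x)|\le\delta,\qquad x,x'\in\Omega_1^T.$$
\end{Theorem}

\bul Let $\lambda_j$ and $\psi_j$ be the Neumann eigenvalues and real orthonormal eigenfunctions of $-\Delta+q$. Gel'fand's problem is to recover the medium from $\{\lambda_j,\psi_j|_\Gamma\}$.

\begin{Corollary}\label{C1}
Let $0<\varepsilon\le1/2$, and let two media satisfy
$$|\lambda_j^{(1)}-\lambda_j^{(2)}|+\|\psi_j^{(1)}-\psi_j^{(2)}\|_{L_2(\Gamma)}\le\varepsilon,\qquad j\le1/\varepsilon.$$
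Then the Gromov--Hausdorff distance between $\Omega_1$ and $\Omega_2$ is at most $C|\log\varepsilon|^{-\alpha}$.
\end{Corollary}

\bul In the scattering problem of \cite{BV}, equation (\ref{wave}) is considered in $\mathbb R^3$, and the wave vanishes for $|x|<-t$. The control $f\in\mathscr F:=L_2([0,\infty)\times S^2)$ and the response $Rf$ are the limits of $|t|\,u((|t|+\tau)\omega,t)$ as $t\to-\infty$ and $t\to+\infty$, respectively. Let $R^\xi$ be the compression of $R$ to the subspace $\mathscr F^\xi$ of controls vanishing for $\tau<\xi$. The main result of \cite{BV} says that $R^\xi$ determines $q$ for $|x|\ge\xi$.

\begin{Theorem}\label{T2}
Let $q_1,q_2$ be real, supported in $B_\Lambda(0)\subset\mathbb R^3$, and bounded by $\Lambda$ in $W^1_\infty$. If $\xi>0$ and $\|R_1^\xi-R_2^\xi\|\le\varepsilon\le1/2$, then
$$\sup_{|x|\ge\xi}|q_1(x)-q_2(x)|\le C|\log\varepsilon|^{-\alpha}.$$
\end{Theorem}

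\bul The logarithm in Theorem \ref{T1} is needed even when the metric is known and flat.

\begin{Theorem}\label{T3}
Let $\Omega=\mathbb T^{n-1}\times[0,3]$, $T=1$, and $k\in\mathbb N$. There is a sequence of pairs of smooth real potentials $q_1,q_2$, supported in a fixed compact subset of $\Omega^T$ and bounded in $C^k$, such that
$$\varepsilon:=\|R_1^{2T}-R_2^{2T}\|_{L_2\to L_2}\to0,\qquad \sup|q_1-q_2|\ge c_k|\log\varepsilon|^{-8nk}.$$
\end{Theorem}

\bul All the upper bounds rest on the following theorem. Put
$$G_s(t):=(4\pi s)^{-1/2}e^{-t^2/4s},\qquad u_s:=G_s*u,$$
the convolution being taken in time.

\begin{Theorem}\label{T4}
There are $N$ and $\delta_0$ with the following property. Let $E\supset\Gamma$ be a nonempty closed subset of $\Omega$, and $r(x):=d(x,E)$. Let $0<\delta\le\delta_0$, $\delta\le T\le\Lambda$, and $0<s\le\delta^N$. Let $u$ be a continuous solution of (\ref{wave}) for all $t\in\mathbb R$, with $|u|\le e^{\Lambda|t|}$. If
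$$|u|\le\exp(-\delta^{-N}s^{-1})\qquad\text{for } r(x)\le\delta,\ |t|\le T,$$
then
$$|u_s|\le\exp(-\delta^{N}s^{-1})\qquad\text{for } r(x)+|t|\le T-\delta.$$
\end{Theorem}

In this theorem no boundary condition is imposed, and $q$ needs only to obey $|q|\le\Lambda$. The boundary may be empty, and then $E$ may be a single point.

\subsubsection*{Comments}

\bul For generic simple metrics and sufficiently long times, H\"older stability is known \cite{SU}. For general manifolds, continuity of the reconstruction was proved in \cite{AKKLT} by compactness. Double logarithmic estimates were obtained by Bosi, Kurylev and Lassas \cite{BKL22} for interior spectral data, and by Burago, Ivanov, Lassas and Lu \cite{BILL} for boundary spectral data.

\bul Unique continuation in optimal time is Tataru's theorem \cite{Tat}, which followed the work of Robbiano \cite{R91}. Quantitative versions are given in \cite{R95,BKL16,LL}. For a fixed $\delta$, Theorem \ref{T4} is an estimate of the kind proved by Laurent and L\'eautaud \cite{LL}. What is new is the dependence on $\delta$. Filippas and Oksanen \cite{FO1,FO2} showed that this dependence governs the stability of the BC-method. Earlier arguments use $\delta^{-C}$ local steps and lose a factor at each of them, which produces the second logarithm.

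Our proof takes $O(|\log\delta|)$ steps. This is possible because Lemma \ref{L2} is uniform for surfaces arbitrarily close to characteristic ones. That lemma does not use Tataru's Carleman estimate. It follows from a lower bound for the Laplacian of $\log\|F(\zeta)\|$, where $F$ is a weighted Laplace transform of the wave.

\bul Several devices are borrowed. Lemma \ref{L1} and the duality in Lemma \ref{L3} follow Robbiano \cite{R91,R95}. The use of harmonic measure and the propagation of low frequency estimates come from \cite{Tat,BKL16,LL}. The cut locus is handled by Calabi's barrier trick. The identity (\ref{blag}) and the localization of waves in thin caps belong to the BC-method \cite{B97}. Theorem \ref{T3} uses a variant of Mandache's counting argument \cite{Man}; see also \cite{KRS}.

\section{Forward problem}

\subsubsection*{Dynamical system: spaces and operators}

\bul Let $H:=-\Delta+q$ with the Neumann condition act in $\mathscr H:=L_2(\Omega)$, and put $S(t):=H^{-1/2}\sin(t\sqrt H)$. The {\it control operator} is $Wf:=u^f(\cdot,0)$. We apply it only to controls that are odd in $t$. For these,
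\begin{equation}\label{dual}
(Wf,\psi)=-\frac12\int (f(t),S(t)\psi)_{L_2(\Gamma)}\,dt,
\end{equation}
and this formula defines $Wf$ for any compactly supported odd $f$. By the finite speed of propagation, $Wf$ is supported in the union of the balls $\overline{B_{|t|}(y)}$ with $(y,t)\in\supp f$. For $f$ smooth in time, (\ref{dual}) gives
\begin{equation}\label{shift}
HWf=-Wf_{tt},\qquad \cos(t\sqrt H)\,Wf=\tfrac12W\big[f(\cdot+t)+f(\cdot-t)\big].
\end{equation}
If $f,g$ are odd, smooth in time and supported in $|t|<T$, then Blagoveshchenskii's identity
\begin{equation}\label{blag}
4(Wf,Wg)=(Jf,R^{2T}g)-(R^{2T}Jf,g),\qquad Jf(t):=\int_{-T}^tf,
\end{equation}
holds. Indeed, by oddness the kernel $S(t)S(t')$ of the left side may be replaced by $H^{-1}[\cos((t-t')\sqrt H)-1]$. Integration by parts in $t$ turns it into $S(t-t')$.

\bul In the next two lemmas, $U$ is a continuous solution of (\ref{wave}) for all $t$, with $|U|\le Ce^{C|t|}$, and $|t_0|\le C$. We often use the elementary estimate
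\begin{equation}\label{tail}
\int_{|t|>\ell}G_s(t)\,e^{C|t|}\,dt\le C'e^{-\ell^2/8s},\qquad \ell\ge0,\ \ 0<s\le1.
\end{equation}

\subsubsection*{Local continuation}

\bul The following is the standard three-ball inequality and its counterpart for the elliptic Cauchy problem (see, e.g., \cite{ARRV}), combined with rescaling and local regularity. In the second case, even reflection across $\Gamma$ gives the estimate up to the boundary.

\begin{Proposition}\label{P1}
There are $a_0>0$ and $\theta\in(0,1)$ with the following property. Let $a\le a_0$, $Z_a:=B_a(x_0)\times(-a,a)$, and let $V(x,p)$ be a bounded solution of $V_{pp}+\Delta V=qV$ in $Z_{20a}$. Assume that either

{\rm(i)} $B_{20a}(x_0)\cap\Gamma=\emptyset$ and $\omega:=B_a(x_0)$, or

{\rm(ii)} $x_0\in\Gamma$, $\partial_\nu V=0$ on $\Gamma$, and $\omega:=B_a(x_0)\cap\Gamma$.

\noindent Then $\sup_{Z_{10a}}|V|\le C\langle V\rangle^\theta(\sup_{Z_{20a}}|V|)^{1-\theta}$, where $\langle V\rangle$ is the root mean square of $V$ over $\omega\times(-a,a)$.
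\end{Proposition}

\begin{Lemma}\label{L1}
There is $L\ge10$ with the following property. Let $x_0,a,\omega$ be as in Proposition \ref{P1}, with $\partial_\nu U=0$ in case {\rm(ii)}. Let $La\le\ell\le1$ and $\lambda\ge C$. If the root mean square of $U(\cdot,t)$ over $\omega$ is at most $e^{-4\lambda}$ for $|t-t_0|\le\ell$, then
$$|U_{\ell^2/\lambda}(x,t_0)|\le e^{-c\lambda},\qquad x\in B_{10a}(x_0).$$
\end{Lemma}

\begin{proof}
Put $V(x,p):=U_{\ell^2/\lambda}(x,t_0+ip)$. Since $|G_s(t+ip)|=e^{p^2/4s}G_s(t)$, estimate (\ref{tail}) gives $|V|\le Ce^{100\lambda/L^2}$ in $Z_{20a}$ and $\langle V\rangle\le Ce^{100\lambda/L^2-\lambda/8}$. Apply Proposition \ref{P1} and choose $L$ with $100/L^2\le\theta/16$.
\end{proof}

\bul The next lemma is the main step. It crosses a time-like surface of slope $1+\beta$, with a constant $c_0$ independent of $\beta$.

\begin{Lemma}\label{L2}
There are $a_0,c_0\in(0,1)$ and $C$ with the following property. Let $a\le a_0$, $B_{4a}(x_0)\cap\Gamma=\emptyset$ and $d(z,x_0)=2a$. Let $\beta>0$, $\ell:=\beta a\le1$ and $\lambda\ge C\log(2+1/\beta)$. Put $h(x):=t_0+(1+\beta)(2a-d(x,z))$. If
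$$|U(x,t)|\le e^{-4\lambda}\qquad\text{for } x\in B_a(x_0),\ \ h(x)-\ell\le t\le h(x),$$
then $|U_{\ell^2/\lambda}(x_0,t)|\le e^{-c_0\lambda}$ for $|t-t_0|\le c_0\ell$.
\end{Lemma}

\begin{proof}
\step1 Put $v(x,p):=U(x,h(x)+\ell p)$. From now on we measure lengths in units of $a$, write $q$ for $a^2q$, and write $B_r$ for $B_r(x_0)$. In $B_1$, the function $\rho:=2-d(\cdot,z)$ is bounded in $C^4$ and obeys $|\nabla\rho|=1$. With $\mu:=1+1/\beta$, equation (\ref{wave}) becomes
$$\Delta v-2\mu Xv_p+(2\mu-1)v_{pp}=qv,\qquad X:=\nabla\rho\cdot\nabla+\tfrac12\Delta\rho .$$
The operator $X$ is skew-symmetric. We have $|v|\le C$ for $|p|\le1$, and $|v|\le e^{-4\lambda}$ for $-1\le p\le0$. The assumption on $\lambda$ allows us to absorb powers of $\mu\lambda$ into exponentials.

For $\omega\in C_0^\infty(-1,1)$ write $[\omega]:=\int\omega v\,dp$. Then
\begin{equation}\label{mom}
(\Delta-q)[\omega]=-2\mu X[\omega']-(2\mu-1)[\omega''],
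\end{equation}
and interior elliptic estimates give
\begin{equation}\label{reg}
\|[\omega]\|_{W^1_{2n}(B_{3/4})}\le C\mu\,\sup_{B_1}\int(|\omega|+|\omega'|+|\omega''|)\,|v|\,dp .
\end{equation}
The norm on the left dominates the norms of $H^1$ and $C^{1/2}$.

Fix $\chi\in C_0^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$, and put $w(\cdot,\zeta):=[\chi e^{-\zeta p}]$. This function is entire in $\zeta$, and
\begin{equation}\label{apriori}
|w|\le C\qquad\text{for }0\le\re\zeta\le2\lambda.
\end{equation}
Fix $\chi_0\in C_0^\infty(B_{3/4})$ equal to $1$ in $B_{1/2}$, and put
$$\varphi:=-\frac\lambda{10}\,d(\cdot,x_0)^2,\qquad F(\zeta):=\chi_0e^\varphi w(\cdot,\zeta),$$
$$P(\zeta):=e^\varphi\big(\Delta-2\mu\zeta X+(2\mu-1)\zeta^2\big)e^{-\varphi}.$$
Let $|\zeta-\lambda|\le3\lambda/4$. Then $|e^{-\zeta p}v|\le Ce^{-\lambda/8}$ on $\supp\chi'$, and $e^\varphi\le e^{-\lambda/40}$ on $\supp\nabla\chi_0$. Hence (\ref{mom})--(\ref{apriori}) and Cauchy's inequality show that, in the disk $D:=\{|\zeta-\lambda|<\lambda/2\}$,
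\begin{equation}\label{eqF}
(P-q)F=\mathcal E,\qquad \|\mathcal E\|+\|\mathcal E'\|\le e^{-\lambda/50},\qquad \|F\|+\|F'\|\le C .
\end{equation}
Primes now denote derivatives in $\zeta$, and the norms are those of $L_2(B_1)$. Note that $F$ and $F'$ are compactly supported functions of class $H^2$.

\step2 Let $D_0:=\{\zeta\in D:\ \|F(\zeta)\|>e^{-\lambda/200}\}$. We claim that
\begin{equation}\label{adj}
\|(P-q)^*F\|\le C\mu\lambda^{3/2}\|F\|,\qquad\zeta\in D_0 .
\end{equation}
By (\ref{eqF}), $\|PF\|\le C\|F\|$ in $D_0$. Explicitly,
$$P=\Delta-2Y-2\mu\zeta X+V,\qquad Y:=\nabla\varphi\cdot\nabla+\tfrac12\Delta\varphi,$$
$$V:=|\nabla\varphi|^2+2\mu\zeta\,\nabla\rho\cdot\nabla\varphi+(2\mu-1)\zeta^2 .$$
Here $Y$ is skew-symmetric with coefficients $O(\lambda)$, and $\|V\|_{C^2}\le C\mu\lambda^2$. The term with $X$ drops out of $\re[\bar\zeta(PF,F)]$. Therefore
$$\lambda\|\nabla F\|^2\le C\lambda^2\|F\|_{H^1}\|F\|+C\mu\lambda^3\|F\|^2,\qquad\text{so that}\qquad\|F\|_{H^1}^2\le C\mu\lambda^2\|F\|^2 .$$
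The symmetric and skew-symmetric parts of $P$ are
$$P_+=\Delta-2i\mu(\im\zeta)X+\re V,\qquad P_-=-2Y-2\mu(\re\zeta)X+i\im V,$$
and $\|P^*F\|^2=\|PF\|^2-2([P_+,P_-]F,F)$. After integration by parts, the contributions to the commutator are bounded as follows:
\begin{center}
\begin{tabular}{ll}
$[\Delta,Y]$ and $\mu\lambda[\Delta,X]$: & $C\mu\lambda\,\|F\|_{H^1}^2$;\\[2pt]
$[\Delta,\im V]$ and $\mu\lambda[X,Y]$: & $C\mu\lambda^2\|F\|_{H^1}\|F\|$;\\[2pt]
$[Y,\re V]$, $\mu\lambda[X,\re V]$ and $\mu\lambda[X,\im V]$: & $C\mu^2\lambda^3\|F\|^2$.
\end{tabular}
\end{center}
The two large first order terms commute with each other. The total is at most $C\mu^2\lambda^3\|F\|^2$, which proves (\ref{adj}).

\step3 We have $P'=-2\mu X+2\mu\nabla\rho\cdot\nabla\varphi+2(2\mu-1)\zeta$. Since $|\nabla\varphi|\le\lambda/5$, $\re\zeta\ge\lambda/2$ and $\mu>1$,
$$\re(P'F,F)\ge\tfrac12\mu\lambda\|F\|^2 .$$
In $D_0$ decompose $F'=bF+F^\perp$, where $b\in\mathbb C$ and $F^\perp\perp F$. Differentiate (\ref{eqF}) in $\zeta$ and take the inner product with $F$:
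$$(P'F,F)=(\mathcal E',F)-b(\mathcal E,F)-(F^\perp,(P-q)^*F).$$
Since $|b|\,\|F\|\le C$, the first two terms on the right are bounded by $Ce^{-\lambda/50}\le\|F\|^2$. With (\ref{adj}) this yields $\|F^\perp\|\ge c\lambda^{-1/2}\|F\|$; the parameter $\mu$ has cancelled. As $F$ is holomorphic,
$$\partial_\zeta\partial_{\bar\zeta}\log\|F\|^2=\frac{\|F^\perp\|^2}{\|F\|^2}\ge\frac{c_1}\lambda\qquad\text{in }D_0 .$$
Thus $\log\|F\|^2-c_1|\zeta-\lambda|^2/\lambda$ is subharmonic in $D_0$. On $\partial D$ it is at most $C-c_1\lambda/4$, and in $D\setminus D_0$ it is at most $-\lambda/100$. By the maximum principle it is at most $-c\lambda$ throughout $D$. Hence $\|F\|\le e^{-c\lambda}$ in a smaller disk $D_1=\{|\zeta-\lambda|\le c_2\lambda\}$.

The weight $e^\varphi$ is comparable to $1$ in $B_{\lambda^{-1/2}}$, and $\|w\|_{C^{1/2}(B_{3/4})}\le C\mu\lambda^2$ by (\ref{reg}). Averaging $w$ over a ball of radius $e^{-c\lambda}$, with $c$ small, we obtain
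$$|w(x_0,\zeta)|\le e^{-c\lambda},\qquad\zeta\in D_1.$$

\step4 Consider the strip $0<\re\zeta<2\lambda$ with $D_1$ removed. By scaling and Hopf's lemma, the harmonic measure of $\partial D_1$ at its points with $|\zeta|\le\lambda$ is at least $c\re\zeta/\lambda$. In view of (\ref{apriori}), the two-constants theorem gives a constant $\kappa\in(0,\frac14]$ such that
$$|w(x_0,\zeta)|\le Ce^{-4\kappa\re\zeta}\qquad\text{for }|\zeta|\le\lambda,\ \re\zeta\ge0.$$
Now we use the inversion formula
$$\big(G_{1/\lambda}*(\chi v)\big)(x_0,p)=\frac1{2\pi i}\int_{\re\zeta=\kappa\lambda}e^{\zeta p+\zeta^2/\lambda}\,w(x_0,\zeta)\,d\zeta .$$
For $|p|\le\kappa$, the exponential is at most $\exp(2\kappa^2\lambda-(\im\zeta)^2/\lambda)$ in modulus. The part $|\zeta|\le\lambda$ contributes $O(\sqrt\lambda\,e^{-2\kappa^2\lambda})$, and the rest contributes $O(e^{-\lambda/8})$. By (\ref{tail}), removing $\chi$ costs $O(e^{-c\lambda})$. Finally, $(G_{1/\lambda}*v)(x_0,p)=U_{\ell^2/\lambda}(x_0,t_0+\ell p)$.
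\end{proof}

\subsubsection*{Continuation up to the characteristic}

\begin{proof}[Proof of Theorem \ref{T4}]
We rescale to $T=1$. Up to constants, this preserves the bounds on the curvature, the injectivity radius and $|q|$, which are all that the interior lemmas use. It changes $s$ by a factor between $\Lambda^{-2}$ and $\delta^{-2}$, and we may replace $\delta$ by $\delta/\Lambda$. These changes are absorbed into $N$. Write the hypothesis as $|u|\le e^{-m}$ for $r\le\delta$, $|t|\le1$.

\step1 Put $\rho:=1-r$. For $b>0$ define
$$\Theta_b(r):=(1-r)^2-br,\qquad O_b:=\{(x,t):\ 0<r<1,\ t^2\le\Theta_b(r)\},\qquad \ell_b(x):=\frac{br}{\rho}.$$
As $b$ decreases, the sets $O_b$ exhaust the double cone $r+|t|<1$, $r>0$. On $O_b$ we have $\ell_b\le\rho$ and $\rho-|t|\ge\ell_b/2$. For a small constant $\varkappa$, consider the statement
$$\mathsf A(b,M):\qquad |u_{\ell_b(x)^2/\lambda}(x,t)|\le e^{-\varkappa\lambda}\quad\text{for all }(x,t)\in O_b\text{ and }\delta^{-1}\le\lambda\le M .$$
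At points with $r\le\delta$, estimate (\ref{tail}) bounds the left side by $e^{-m}+Ce^{-\lambda/32}$. So the inequality holds there whenever $M\le m$. In particular, $\mathsf A(1/\delta,m)$ is true. We shall find constants $\gamma_3,c_*\in(0,1)$ such that
\begin{equation}\label{ind}
\mathsf A(b,M)\ \Longrightarrow\ \mathsf A(b',c_*M),\qquad b':=(1-\gamma_3)b,
\end{equation}
for $b\ge\delta^2$ and $M\le m$. The small constants are chosen in the order $\gamma_1,\gamma_2,\gamma_3,\varkappa,c_*,\delta_0$.

Take $(x_0,t)\in O_{b'}$ with $r(x_0)>\delta$, and take $\delta^{-1}\le\lambda\le c_*M$. If $(x_0,t)\in O_b$, it suffices to use $\mathsf A(b,M)$ with $\lambda(1-\gamma_3)^{-2}$ in place of $\lambda$. So assume, by symmetry in time, that $t\ge0$ and $\Theta_b<t^2\le\Theta_{b'}$. From now on $r,\rho$ and $\ell:=\ell_b$ denote the values at $x_0$. Note that $br\le2\rho^2$.

The ball $B:=B_{r\rho/4}(x_0)$ does not meet $E$, and $\frac35\ell\le\ell_b\le\frac53\ell$ in it. Put $U:=u_{4\ell^2/M}$. Then $|U|\le Ce^{C|t|}$, and $\mathsf A(b,M)$ gives
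$$|U|\le e^{-\varkappa M/16}\qquad\text{on }O_b\cap(B\times\mathbb R).$$
The quantity to be estimated is $U_{s'}(x_0,t)$, where
$$s'=\frac{(1-\gamma_3)^2\ell^2}\lambda-\frac{4\ell^2}M\in\Big[\frac{\ell^2}{4\lambda},\frac{\ell^2}\lambda\Big].$$
In the next two steps we check that Lemma \ref{L1} or Lemma \ref{L2} applies to $U$ and covers $(x_0,t)$, with a time scale $\ell_*\asymp\ell$. The implied constants depend only on $\gamma_1,\gamma_2$. We use the lemma with $\lambda_*:=\ell_*^2/s'\asymp\lambda$. It gives the bound $e^{-c\lambda_*}\le e^{-\varkappa\lambda}$ if $\varkappa$ is small. Its hypothesis $4\lambda_*\le\varkappa M/16$ then holds if $c_*$ is small. This will prove (\ref{ind}).

\step2 Suppose that $\Theta_b(r)\le\gamma_1^2\rho^2$. With $\gamma_3\le\gamma_1^2$ we have $t\le2\gamma_1\rho$ and $\Theta_b(r)\ge-2\gamma_1^2\rho^2$. Also $br\ge\rho^2/2$. Hence $\ell\asymp\rho$ and
$$-\Theta_b'(r)=2\rho+b\ge\frac\rho{2r}.$$
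Put $a:=22\gamma_1^2r\rho$. By convexity, $\Theta_b(r')\ge9\gamma_1^2\rho^2$ for $r'\le r-a$. Let $z$ lie at distance $2a$ from $x_0$ on a shortest path from $x_0$ to $E$. Then
$$B_a(z)\times[t-\ell_*,t+\ell_*]\subset O_b,\qquad \ell_*:=\gamma_1\rho .$$
For small $\gamma_1$ we have $a\le a_0$, $La\le\ell_*$ and $B_{20a}(z)\subset B$. So Lemma \ref{L1} applies with center $z$ and covers $(x_0,t)$.

\step3 Suppose that $\Theta_b(r)>\gamma_1^2\rho^2$. Put $\vartheta:=\sqrt{\Theta_b}$ and $\beta:=-\vartheta'(r)-1$. In this step the constants may depend on $\gamma_1$, but not on $\gamma_2$. Since $\rho-\vartheta(r)\asymp\ell$ and $\ell+b=b/\rho$,
$$\beta=\frac{\rho-\vartheta(r)+b/2}{\vartheta(r)}\asymp\frac b{\rho^2}.$$
In particular $\beta\ge c\delta^2$, so the lower bound on $\lambda_*$ in Lemma \ref{L2} holds for small $\delta_0$. Put $a:=\gamma_2r\rho$ and $\ell_*:=\beta a\asymp\gamma_2\ell$. For $|r'-r|\le a$ we have $|\Theta_b(r')-\Theta_b(r)|\le4\gamma_2\rho^2$. For small $\gamma_2$ this gives $\vartheta(r')\asymp\rho$ and
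$$a^2|\vartheta''(r')|=a^2\,\frac{b+b^2/4}{\vartheta(r')^3}\le C\gamma_2^2\,\ell\,(r+br)\le\frac{c_0\ell_*}2 .$$
Again let $z$ lie at distance $2a$ from $x_0$ on a shortest path to $E$. For $x\in B_a(x_0)$, the triangle inequality gives $r(x)\le r':=r-2a+d(x,z)$, and $|r'-r|\le a$. Since $\vartheta$ decreases, Taylor's formula yields
$$\vartheta(r(x))\ge h(x):=t_0+(1+\beta)(2a-d(x,z)),\qquad t_0:=\vartheta(r)-\frac{c_0\ell_*}2 .$$
Moreover, $h(x)-\ell_*\ge\gamma_1\rho-C\gamma_2\rho>0$. So the strip of Lemma \ref{L2} lies in $O_b$. Finally,
$$0<t-\vartheta(r)\le\frac{\gamma_3br}{\vartheta(r)}\le\frac{\gamma_3\ell}{\gamma_1}\le\frac{c_0\ell_*}2$$
for small $\gamma_3$. Thus Lemma \ref{L2} covers $(x_0,t)$, and (\ref{ind}) is proved.

\step4 After $O(|\log\delta|)$ applications of (\ref{ind}), we reach $\mathsf A(b,\delta^{N_0}m)$ with $\delta^2/2\le b\le\delta^2$ and a constant $N_0$. A point with $r\ge\delta$ and $r+|t|\le1-\delta$ belongs to this $O_b$, and $\delta^3/2\le\ell_b\le\delta$ there. If $s\le\delta^8$ and $m\ge\delta^{-N_0}/s$, we may take $\lambda=\ell_b^2/s$ and obtain $|u_s|\le\exp(-\varkappa\delta^6/4s)$. For $r\le\delta$ the assertion follows directly from (\ref{tail}).
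\end{proof}

\subsubsection*{Cost of control}

\begin{Lemma}\label{L3}
There is $N$ with the following property. Let $0<\eta\le\sigma\le c$ and $3\sigma\le\xi\le\Lambda$. Let $\phi\in H^1(\Omega)$ and $Q\subset\Gamma\times\mathbb R$ be as in one of two cases:

{\rm(a)} $\supp\phi\subset\{\tau\le\xi-\sigma\}$ and $Q=\Gamma\times[-\xi,\xi]$;

{\rm(b)} $\supp\phi\subset B_\sigma(x)$, where $\tau(x)=d(x,y)=\xi+3\sigma$ for some $y\in\Gamma$, and
$$Q=\big(\Gamma\times[-\xi,\xi]\big)\cup\big((\Gamma\cap\overline{B_\sigma(y)})\times[-\xi-L\sigma,\xi+L\sigma]\big).$$
Then there is an odd control $f$ supported in $Q$ such that
\begin{equation}\label{cost}
\|Wf-\phi\|\le\eta\|\phi\|_{H^1},\qquad\|f\|_{H^3(\mathbb R;L_2(\Gamma))}\le\exp(\eta^{-N})\|\phi\|_{H^1}.
\end{equation}
If $\phi\in\operatorname{Dom}H$, then also $\|HWf\|\le C(\|H\phi\|+\|\phi\|)$.
\end{Lemma}

\begin{proof}
\step1 In case (a) put $E:=\Gamma$. In case (b) put $E:=\Gamma\cup\{z\}$, where $z$ lies at distance $6\sigma$ from $y$ on a shortest path from $y$ to $x$. In both cases $r:=d(\cdot,E)\le\xi-\sigma$ on $\supp\phi$.

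Let $Q'$ be obtained from $Q$ by shortening the time intervals by $\sigma/10$ at both ends. Let $N_1$ be the exponent of Theorem \ref{T4}, and put $s:=\eta^{2N_1+10}$, $s_0:=\eta^{2N_1+3}s$. Suppose that $\|\psi\|\le1$ and that $v(t):=S(t)\psi$ obeys $\|v\|_{L_2(Q')}\le e^{-1/s_0}$. Consider
$$u:=s_0^n\,\partial_tG_{s_0}*v=s_0^n\,e^{-s_0H}\cos(t\sqrt H)\psi .$$
The heat kernel bound $\|e^{-s_0H}\|_{L_2\to L_\infty}\le Cs_0^{-n/4}$ gives $|u|\le s_0e^{\Lambda|t|}$. By the trace theorem and (\ref{tail}), the $L_2$-norm of $u(\cdot,t)$ over $\Gamma$ is $O(e^{-c\sigma^2/s_0})$ for $|t|\le\xi-\sigma/5$. In case (b), the same holds over $\Gamma\cap B_\sigma(y)$ for $|t|\le\xi+L\sigma-\sigma/5$.

Apply Lemma \ref{L1} at every point of $\Gamma$ with $\ell=La=\sigma/10$. In case (b), apply it also at $y$ with $\ell=La=L\sigma$. Each time take $\lambda=\ell^2/s_1$, where $s_1:=C_1s_0$ and $C_1$ is large. We obtain
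\begin{equation}\label{start}
|u_{s_1}|\le e^{-c\sigma^2/s_0}\qquad\text{for } r\le\sigma/L,\ \ |t|\le\xi-\sigma/2 .
\end{equation}
Theorem \ref{T4} with $\delta=\sigma/L\ge\eta^2$ and $T=\xi-\sigma/2$ now gives
$$|e^{-s_2H}\psi|\le s_0^{-n}\exp(-\eta^{-10})\quad\text{on }\supp\phi,\qquad s_2:=s+s_1+s_0\le2s .$$
Since $\|\phi-e^{-s_2H}\phi\|\le C\sqrt{s_2}\,\|\phi\|_{H^1}$, it follows that $|(\phi,\psi)|\le\eta^4\|\phi\|_{H^1}$.

\step2 By homogeneity, every $\psi\in\mathscr H$ satisfies
$$|(\phi,\psi)|\le\|\phi\|_{H^1}\big(\eta^4\|\psi\|+e^{1/s_0}\|S(\cdot)\psi\|_{L_2(Q')}\big).$$
The Hahn--Banach theorem and (\ref{dual}) provide an odd $f_0\in L_2(Q')$ with $\|Wf_0-\phi\|\le\eta^4\|\phi\|_{H^1}$ and $\|f_0\|\le2e^{1/s_0}\|\phi\|_{H^1}$.

Let $\chi_h(t)=h^{-1}\chi(t/h)$ be an even nonnegative mollifier supported in $[-h,h]$. Put $f:=\chi_h*f_0$ with $h=\eta^2$. By (\ref{shift}), $Wf=\hat\chi(h\sqrt H)Wf_0$. All the assertions follow from the bounds
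$$\|\hat\chi(h\sqrt H)\|\le C,\qquad\|H\hat\chi(h\sqrt H)\|\le Ch^{-2},\qquad\|\hat\chi(h\sqrt H)\phi-\phi\|\le Ch\|\phi\|_{H^1}.$$
\end{proof}

\section{Inverse problem}

\subsubsection*{Twin states}

\bul We begin the proof of Theorem \ref{T1}. It suffices to obtain its conclusions with $C\delta$ in place of $\delta$. Put $\eta:=\delta^K$ and assume that $\|R_1^{2T}-R_2^{2T}\|\le\exp(-3\eta^{-N})$, with $N$ from Lemma \ref{L3}. The large constant $K$ is fixed at the end of the proof.

Call a quantity {\it tame} if it is $O(\delta^{-C})$, and {\it negligible} if it is $O(\eta^c\delta^{-C})$, with constants independent of $K$. The sign $\equiv$ means equality up to a negligible term, in $L_2$ for functions. For large $K$, the negligible terms below are smaller than any of the fixed powers of $\delta$ that we use.

A state $\phi\in\operatorname{Dom}H_j$ is tame if $\|\phi\|+\|H_j\phi\|$ is tame. An odd control supported in $|t|<T$ is {\it admissible} if its norm in $H^3(\mathbb R;L_2(\Gamma))$ is at most a tame multiple of $\exp(\eta^{-N})$. By (\ref{blag}) and (\ref{shift}), admissible controls obey
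\begin{equation}\label{iso}
(H_1^iW_1f,H_1^kW_1g)\equiv(H_2^iW_2f,H_2^kW_2g),\qquad i,k\in\{0,1\}.
\end{equation}
In particular, $W_1f$ is tame if and only if $W_2f$ is.

Tame states $\phi\in\mathscr H_1$ and $\psi\in\mathscr H_2$ are called {\it twins} if $\phi\equiv W_1f$ and $\psi\equiv W_2f$ for some admissible $f$ with tame $W_1f$. By (\ref{iso}), a twin is unique up to $\equiv$, and
\begin{equation}\label{twin}
\|\phi\|\equiv\|\psi\|,\qquad(H_1\phi,\phi)\equiv(H_2\psi,\psi).
\end{equation}
Everything below remains true with the two media interchanged.

\begin{Lemma}\label{L4}
Let $\delta^{200}\le\sigma\le\delta^8$. Let $x\in\Omega_1$ obey $\delta/2\le\tau_1(x)\le T-\delta/2$, and let $y\in\Gamma$ be nearest to $x$. For a suitable $C$, the cap
$$\mathcal K:=\{x'\in\Omega_2:\ \tau_2(x')\ge\tau_1(x)-3\sigma,\ \ d_2(x',y)\le\tau_1(x)+C\sigma\}$$
has diameter $O(\sigma^{1/4})$, and every tame $\phi$ supported in $B_\sigma(x)$ has a twin that is negligible outside $\mathcal K$. The corresponding control is supported in $|t|\le T-\delta/4$.
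\end{Lemma}

\begin{proof}
\step1 Put $\xi:=\tau_1(x)-3\sigma$. Take $f$ from Lemma \ref{L3}(b) for the first medium. Then $\psi:=W_2f$ is a twin of $\phi$, and it is supported in $\{\tau_2\le\xi\}\cup\mathcal K$.

Let $\chi\ge0$ be a piecewise linear function of $\tau_2$, equal to $1$ for $\tau_2\le\xi$ and to $0$ for $\tau_2\ge\xi+\sigma$. Lemma \ref{L3}(a) for the second medium gives an admissible $g$, supported in $|t|\le\xi+2\sigma$, with $W_2g\equiv\chi\psi$. By (\ref{iso}), $\|W_1g\|$ is tame. Also $W_1g$ vanishes in $B_\sigma(x)$. Therefore
$$(\psi,\chi\psi)\equiv(W_2f,W_2g)\equiv(W_1f,W_1g)\equiv(\phi,W_1g)=0,$$
and $\psi$ is negligible in $\{\tau_2\le\xi\}$.

\step2 Join $y$ to $x'\in\mathcal K$ by a shortest ambient geodesic $\gamma$. Its length is $\xi+O(\sigma)$. Let $\theta$ be its angle with the inward normal at $y$. The signed distance $\tau_2$ is $1$-Lipschitz and is bounded in $C^2$ near $\Gamma$. Hence, for small $t$,
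$$t-C\sigma\le\tau_2(\gamma(t))\le t\cos\theta+Ct^2 .$$
Taking $t=\sqrt\sigma$, we get $\theta\le C\sigma^{1/4}$. By the curvature bound, $x'$ lies within $C\sigma^{1/4}$ of the end of the normal geodesic of length $\xi$ from $y$. Ambient and intrinsic distances between points of $\mathcal K$ agree, since $\sigma^{1/4}\ll\delta$.
\end{proof}

\subsubsection*{Distances}

\bul Put $\varsigma:=\delta^{32}$. Let $x_j\in\Omega_j$ obey $\delta/2\le\tau_j(x_j)\le T-\delta/2$. We say that $x_1$ and $x_2$ are {\it linked} if there are twins of norm at least $1/2$ supported in $B_\varsigma(x_1)$ and $B_\varsigma(x_2)$.

Every $x_1$ with $\delta\le\tau_1(x_1)\le T-\delta$ is linked to some point. To see this, apply Lemma \ref{L4} with $\sigma=\varsigma^5$ to a normalized bump function. The cap is nonempty by (\ref{twin}). Choose $x_2$ in it, and multiply the twin by a smooth cutoff supported in $B_\varsigma(x_2)$.

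Conversely, let $x_1,x_2$ be linked, and apply Lemma \ref{L4} at $x_1$ with $\sigma=3\varsigma$. By the uniqueness of twins, the cap meets $B_\varsigma(x_2)$. This has two consequences.
\begin{itemize}
\item[(L1)] $|\tau_1(x_1)-\tau_2(x_2)|\le C\varsigma$, and $d_2(x_2,y)\le\tau_1(x_1)+C\varsigma$ for $y\in\Gamma$ nearest to $x_1$.
\item[(L2)] Every tame state supported in $B_{3\varsigma}(x_1)$ has a twin that is negligible outside $B_{C\delta^8}(x_2)$.
\end{itemize}

\begin{Lemma}\label{L5}
Let $x_1,x_2$ and $x_1',x_2'$ be linked pairs, and let $t:=d_1(x_1,x_1')\le\delta/8$. Then $d_2(x_2,x_2')\le t+C\delta^8$.
\end{Lemma}

\begin{proof}
For $t\le2\varsigma$ this follows from (L2). For $t>2\varsigma$ we send a geometrical optics packet from $x_1$ to $x_1'$.

Extend the geodesic from $x_1$ to $x_1'$ backwards by a small fixed length in the ambient manifold. Let $\rho$ be the distance from the new end point, and put $X:=\nabla\rho\cdot\nabla+\frac12\Delta\rho$. Let $A_0$ be a normalized bump function in $B_{c\varsigma}(x_1)$. For $|t'|\le t$ let $A(t')$ solve $\partial_{t'}A+XA=0$, $A(0)=A_0$. Then $\|A(t')\|=1$, $A(t)$ is supported in $B_\varsigma(x_1')$, and $A(-t)$ vanishes in this ball.

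Put $k:=\varsigma^{-4}$ and $v(t'):=e^{ik(\rho-t')}A(t')$. Then
$$(\partial_{t'}^2+H_1)v=e^{ik(\rho-t')}(\partial_{t'}^2+H_1)A .$$
One integration by parts shows that the right side has norm $O(k^{-1}\varsigma^{-3})=O(\varsigma)$ in the dual of $H^1$. For the tame states $\phi:=v(0)$ and $\phi':=v(t)$, Duhamel's formula gives $\cos(t\sqrt{H_1})\phi=\frac12(v(t)+v(-t))+O(\varsigma)$. Hence
$$(\cos(t\sqrt{H_1})\phi,\phi')=\tfrac12+O(\varsigma).$$

Let $\psi,\psi'$ be the twins given by (L2). Their controls remain supported inside $(-T,T)$ after shifts by $\pm t$. So (\ref{shift}) and (\ref{iso}) give $|(\cos(t\sqrt{H_2})\psi,\psi')|\ge1/3$. If $d_2(x_2,x_2')$ exceeded $t+C\delta^8$ with $C$ large, this product would be negligible by the finite speed of propagation.
\end{proof}

By symmetry, linked pairs obey
\begin{equation}\label{local}
|d_1(x_1,x_1')-d_2(x_2,x_2')|\le C\delta^8\qquad\text{if }d_1(x_1,x_1')\le\delta/10 .
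\end{equation}

\bul Now take any two linked pairs whose four points satisfy $\delta\le\tau_j\le T-\delta$. We claim that
\begin{equation}\label{global}
|d_1^T(x_1,x_1')-d_2^T(x_2,x_2')|\le C\delta .
\end{equation}
It suffices to prove $d_2^T\le d_1^T+C\delta$. If $d_1(x_1,x_1')\ge2T-\tau_1(x_1)-\tau_1(x_1')-2\delta$, this follows from (L1).

Otherwise, a shortest path from $x_1$ to $x_1'$ lies in $\{\tau_1\le T-\delta\}$. Push it along the normals into $\{\tau_1\ge\delta\}$; its length grows by at most $C\delta$. Divide it into at most $C/\delta$ arcs of length at most $\delta/10$, and choose a linked point for each division point. Summing (\ref{local}), we get $d_2(x_2,x_2')\le d_1(x_1,x_1')+C\delta$. This proves (\ref{global}).

\subsubsection*{Potential}

\begin{Lemma}\label{L6}
If $x_1,x_2$ are linked and $2\delta\le\tau_1(x_1)\le T-2\delta$, then $|q_1(x_1)-q_2(x_2)|\le C\delta$.
\end{Lemma}

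\begin{proof}
Let $\mu_j(\varrho)$ be the first Dirichlet eigenvalue of $-\Delta$ in $B_\varrho(x_j)\subset\Omega_j$. For $\varrho\asymp\delta$ we have $\mu_j(\varrho)\le C\delta^{-2}$. Dilation in normal coordinates shows that a change of $\varrho$ by $O(\delta^8)$ changes $\mu_j(\varrho)$ by $O(\delta^5)$.

\step1 We first compare the two metrics. Take an orthonormal frame $e_i$ at $x_1$, the points $p_i:=\exp_{x_1}(\delta e_i/40)$, and points $p_i'$ linked to them. By (\ref{local}), the directions from $x_2$ to the points $p_i'$ are orthonormal up to $O(\delta^2)$. So the distances to $p_i$ and to $p_i'$ define charts $\kappa_1,\kappa_2$ in balls of radius $c\delta$ about $x_1,x_2$. These charts are uniformly bi-Lipschitz and have second derivatives $O(\delta^{-1})$.

On a ball of radius $c'\delta$ about $x_1$, put $\Xi:=\kappa_2^{-1}\circ\kappa_1$. By (\ref{local}), $\Xi(x)$ lies within $C\delta^8$ of any point linked to $x$. Hence $\Xi$ changes distances by at most $C\delta^8$. Test this on geodesic segments of length $h=\delta^{9/2}$. For unit vectors $e$ we get
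$$\big|\,|d\Xi(e)|-1\big|\le C\delta^8/h+Ch/\delta\le C\delta^{7/2}.$$
Fix $\varrho=c''\delta$ with $c''$ small. Transplanting test functions by $\Xi$ and $\Xi^{-1}$, we obtain
\begin{equation}\label{mu}
|\mu_1(\varrho)-\mu_2(\varrho)|\le C\delta^{3/2}.
\end{equation}

\step2 There is a tame $\phi$ supported in $B_\varrho(x_1)$ with $\|\phi\|=1$ and $\|\nabla\phi\|^2\le\mu_1(\varrho)+\delta$. Indeed, take the first eigenfunction of $B_{\varrho-2\varsigma}(x_1)$ extended by zero, apply the smoothing operator $\hat\chi(\varsigma\sqrt{-\Delta})$ as in Lemma \ref{L3}, and normalize.

By a partition of unity, split $\phi$ into a tame number of tame states supported in balls of radius $\varsigma$. By (L2) and (\ref{local}), the sum of their twins is negligible outside $B_{\varrho+C\delta^8}(x_2)$. After a cutoff, $\phi$ has a twin $\psi$ supported in such a ball. Since the potentials are Lipschitz, (\ref{twin}) gives
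$$\mu_2(\varrho+C\delta^8)+q_2(x_2)-C\delta\le(H_2\psi,\psi)\equiv(H_1\phi,\phi)\le\mu_1(\varrho)+q_1(x_1)+C\delta .$$
By (\ref{mu}), $q_2(x_2)\le q_1(x_1)+C\delta$. The opposite inequality follows by interchanging the media.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
For $x\in\Omega_1^T$ choose a nearest point $x_1$ of the set $\{2\delta\le\tau_1\le T-2\delta\}$. Then $d_1(x,x_1)\le2\delta$. Let $\Phi x$ be a point linked to $x_1$. For $x\in\Gamma$, (L1) gives $d_2(\Phi x,x)\le3\delta$, so we may redefine $\Phi x:=x$.

The two inequalities of the theorem, with $C\delta$, follow from (\ref{global}) and Lemma \ref{L6}. Every $x_2$ with $3\delta\le\tau_2(x_2)\le T-3\delta$ is linked to some $x_1$, and $d_2(x_2,\Phi x_1)\le C\delta^8$ by (L1) and (\ref{local}). So the image of $\Phi$ is $4\delta$-dense.
\end{proof}

\subsubsection*{Spectral data}

\begin{proof}[Proof of Corollary \ref{C1}]
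Take $T=2\Lambda$. We have
$$R^{2T}f(t)=\sum_j\psi_j|_\Gamma\int_{-T}^t\frac{1-\cos((t-t')\sqrt{\lambda_j})}{\lambda_j}\,(f_t(t'),\psi_j)_{L_2(\Gamma)}\,dt' .$$
In our class of media, $cj^{2/n}-C\le\lambda_j\le Cj^{2/n}$. Apply the trace inequality $\|v\|^2_{L_2(\Gamma)}\le C\|v\|\,\|v\|_{H^1}$ on dyadic spectral intervals. By duality,
$$\sum_{\lambda_j>M}\lambda_j^{-1}|(g,\psi_j)_{L_2(\Gamma)}|^2\le CM^{-1/2}\|g\|^2_{L_2(\Gamma)},\qquad M\ge1 .$$
So, for large $J$, the terms with $j>J$ form an operator of norm $O(J^{-1/n})$. The sums of the first $J\le1/\varepsilon$ terms for the two media differ by $O(\varepsilon J^C)$. Choosing $J\asymp\varepsilon^{-c}$, we get $\|R_1^{2T}-R_2^{2T}\|\le C\varepsilon^{c}$. It remains to apply Theorem \ref{T1} with $2\Lambda$ in place of $\Lambda$, noting that $\Omega_j^T=\Omega_j$ and $d_j^T=d_j$.
\end{proof}

\subsubsection*{Scattering data}

Now $H=-\Delta+q$ acts in $L_2(\mathbb R^3)$, $Wf=u^f(\cdot,0)$ is the control operator of the scattering system, and $\tau$ is the argument of controls. We put $a:=\Lambda$ and write $B_r$ for $B_r(0)$.

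We use the following facts from \cite[Section 2]{BV}. The relation $W^*W=I+R$ holds. For $f\in\mathscr F^\xi$, the state $Wf$ vanishes in $B_\xi$, and outside $B_{2a}$ it does not depend on $q$. Shifts of controls produce time shifts of waves, so (\ref{shift}) holds as long as the supports stay in $\tau>0$. Consequently,
\begin{equation}\label{scat}
|(W_1f,W_1g)_{L_2(B_{4a})}-(W_2f,W_2g)_{L_2(B_{4a})}|\le\varepsilon\|f\|\,\|g\|,\qquad f,g\in\mathscr F^\xi .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2}]
\step1 We first prove an analog of Lemma \ref{L3}(a). Let $0<\xi'\le2a$ and $\supp\phi\subset\{\xi'+\sigma\le|x|\le4a\}$. We claim that some $f\in\mathscr F^{\xi'}$ satisfies the bounds of that lemma, the norms of $Wf-\phi$ and $HWf$ being taken over $B_{9a/2}$.

Let $\psi$ be supported in $\overline{B_{5a}}$, $\|\psi\|\le1$, and put $v:=\cos(t\sqrt H)\psi$. Let $F(\tau,\omega):=\lim_{t\to\infty}t\,v((t+\tau)\omega,t)$. It vanishes for $\tau>5a$, and Green's formula gives $W^*\psi=2F$. For $|x|=r>5a$ and $t\ge0$ the wave $v$ is free and outgoing. So its spherical harmonic components have the classical multipole form
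$$r\,v_l(r,t)=F_l(r-t)+\frac1r\int_{r-t}^\infty P_l'\Big(\frac{\tau+t}r\Big)F_l(\tau)\,d\tau,$$
where $P_l$ is the Legendre polynomial. Suppose that $\|F\|_{L_2(\tau>\xi'+\sigma/10)}\le e^{-m}$. Then $v_l=O(e^{Cl-m})$ in $L_2$ on the set $\{5a<|x|<7a,\ |t|\le|x|-\xi'-\sigma/10\}$.

Take $s_0$ as in Lemma \ref{L3} and put $u:=s_0^3\,v_{s_0}$. For bounded $t$, this function and its gradient are bounded. For $|x|>a$ and $|p|<1$, the function $u(x,t+ip)$ is harmonic in $(x,p)$ and is $O(e^{C/s_0})$. By interior analyticity, $u_l=O(e^{C/s_0-cl})$ for $5a\le|x|\le7a$.

Split the expansion of $u$ at $l=C_1/s_0$, and take $m=C_2/s_0$ with $1\ll C_1\ll C_2$. We use (\ref{tail}) for the low modes, and the gradient bound to pass from $L_2$ to pointwise values. The result is
$$|u|\le e^{-c\sigma^2/s_0}\qquad\text{for }6a-\sigma/10\le|x|\le6a,\ \ |t|\le6a-\xi'-\sigma/2 .$$
This is the counterpart of (\ref{start}) for $\Omega=\overline{B_{6a}}$ and $E=\Gamma$. Theorem \ref{T4} and duality, used as in Lemma \ref{L3}, approximate $\phi$ in $L_2(B_{5a})$. The smoothing operator $\hat\chi(h\sqrt H)$ has propagation distance $h$, so the final bounds hold in $B_{9a/2}$. This proves the claim.

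We may also move the origin to a point $z$ with $|z|\le\delta$. Then states supported in $B_{3a}\setminus B_{\xi'+\sigma}(z)$ are approximated in $B_{4a}$ by means of controls supported in $\{\tau\ge\xi'+z\cdot\omega\}$. For either potential, the states produced by such controls vanish in $B_{\xi'}(z)$.

\step2 Let $\eta=\delta^K$ and $\varepsilon\le\exp(-3\eta^{-N})$. Define twins as before, with controls in $\mathscr F^\xi$ and norms over $B_{4a}$. Then (\ref{scat}) gives (\ref{iso}), and (\ref{twin}) holds for twins supported inside $B_{4a}$.

Let $\sigma:=\delta^{17}$ and $\xi+\delta\le|x_0|\le a+\delta$. Let $\phi$ be tame and supported in $B_\sigma(x_0)$. By Step 1, it has a twin $\psi=W_2f$ that vanishes for $|x|<|x_0|-2\sigma$. For $2a\le|x|\le4a$ this twin equals $W_1f$ and is negligible.

Put $z:=\delta x_0/(4|x_0|)$ and $\xi':=|x_0-z|+\sigma$. Take a cutoff $\chi\ge0$ supported in $B_{3a}\setminus B_{\xi'+\sigma}(z)$ and equal to $1$ in $B_{2a}\setminus B_{\xi'+2\sigma}(z)$. By Step 1, $\chi\psi\equiv W_2g$, where $W_1g$ vanishes on $\supp\phi$. Here $g\in\mathscr F^\xi$, because $\xi'-|z|\ge\xi$. As in Lemma \ref{L4}, we get $(\psi,\chi\psi)\equiv0$. Thus $\psi$ is negligible outside the cap
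$$\{|x|\ge|x_0|-2\sigma,\ \ |x-z|\le|x_0-z|+3\sigma\}.$$
This cap lies within $C\sqrt{\sigma/\delta}=C\delta^8$ of $x_0$.

We have proved (L2), with each point linked to itself. Step 2 of the proof of Lemma \ref{L6}, with $\varrho=\delta$ and $\mu_1=\mu_2$, gives $|q_1-q_2|\le C\delta$ for $\xi+2\delta\le|x|\le a$. The potentials are Lipschitz and vanish for $|x|\ge a$, so the bound extends to all $|x|\ge\xi$.
\end{proof}

\subsubsection*{Sharpness}

\begin{proof}[Proof of Theorem \ref{T3}]
\step1 Use coordinates $(y,z)\in\mathbb T^{n-1}\times[0,3]$. Fix a function $\chi$ of Gevrey class $2$ with $\supp\chi\subset(\frac12,1)$ and $\max|\chi|=1$. Consider the potentials $q=\chi(z)b(y_1)$ with $|b|\le1$, and denote the response operator by $R_b$.

During the time $2$, the difference $R_b-R_0$ involves only the face $z=0$. Reflect evenly across this face. A wave scattered by both copies of $q$ has no time to return to it. So $R_b-R_0$ is a convolution in time, and its kernel $K_b(t,y,y')$ is four times the scattered part of the Green function for the single potential $q$ on $\mathbb T^{n-1}\times\mathbb R$, taken at $z=z'=0$.

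Take the Laplace transform on the line $\re\kappa=2$. The free resolvent $\mathcal G:=(\kappa^2-\Delta)^{-1}$ has norm at most $1/4$. Put $\mathcal T:=q(I+\mathcal Gq)^{-1}$ and $\omega_j:=\sqrt{\kappa^2+|j|^2}$, where $\re\omega_j>0$ and $j\in\mathbb Z^{n-1}$. Up to a constant factor, the Fourier coefficients of the transformed kernel are
$$m_{jj'}=\frac1{\omega_j\omega_{j'}}\int e^{-ij'\cdot y-\omega_{j'}z}\ \mathcal Te^{ij\cdot y-\omega_jz}\,dy\,dz .$$

Replace $\chi$ by $\chi(\cdot-h)$ with small $h$. This multiplies $m_{jj'}$ by $e^{-(\omega_j+\omega_{j'})h}$. On the other hand, Gevrey classes are closed under inversion, so $\|\partial_h^p\mathcal T\|\le C^{p+1}p!^2$ uniformly in $b$ and $\kappa$. Therefore
$$|\omega_j+\omega_{j'}|^p\,|m_{jj'}|\le C^{p+1}p!^2,\qquad p\ge0.$$
The numbers $\omega_j$ lie in one quadrant, and $|\omega_j|^2\ge2\max(|\kappa|,|j|)$. Optimizing in $p$, we get
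$$|m_{jj'}|\le C\exp\big(-c(|\kappa|+|j|+|j'|)^{1/4}\big).$$
So the kernels $K_b$ are uniformly bounded in Gevrey class $4$ on bounded time intervals. Multiply them by a fixed Gevrey cutoff equal to $1$ for $0\le t\le2$, and extend them periodically in $t$. Their Fourier coefficients obey $|\hat K_b(\nu)|\le C\exp(-c|\nu|^{1/4})$ for $\nu\in\mathbb Z^{2n-1}$.

\step2 Let $b$ range over the real trigonometric polynomials of degree at most $J$ with $\|b\|_{C^k}=1$. They form a sphere of dimension $2J$, and $K_b$ depends continuously on $b$. By the Borsuk--Ulam theorem, there is $b$ such that $\hat K_b(\nu)=\hat K_{-b}(\nu)$ for all $|\nu|\le cJ^{1/(2n-1)}$. Then
$$\|R_b-R_{-b}\|_{L_2\to L_2}\le C\exp(-cJ^{1/(8n)}),$$
whereas $\sup|b|\ge c_kJ^{-k}$ by Bernstein's inequality. It remains to let $J\to\infty$.
\end{proof}

In this example, a map $\Phi$ as in Theorem \ref{T1} preserves the distances from the points of $\supp q$ to $\Gamma$ and to their nearest boundary points, up to $\delta$. Hence it moves these points by $O(\sqrt\delta)$, and $\sup|q_1-q_2|\le C\sqrt\delta$. So the freedom in the choice of $\Phi$ does not remove the logarithm.

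\subsubsection*{Comments}

\bul The exponents given by the proofs are far from optimal, and we do not know their best values. Theorem \ref{T3} concerns the time-optimal boundary problem; we claim no lower bound in the settings of Corollary \ref{C1} and Theorem \ref{T2}.

\bul We used Neumann controls, whereas \cite{B26} is written for Dirichlet controls. We also used the whole boundary. The condition $E\supset\Gamma$ in Theorem \ref{T4} keeps the shortest paths away from $\Gamma$. With data on a part of the boundary, such paths may creep along the rest of it, and our argument does not cover this case.

\bigskip
\noindent{\bf Key words:} boundary control method, time-optimal reconstruction, logarithmic stability, Gel'fand's inverse problem, inverse scattering, quantitative unique continuation.

\medskip
\noindent{\bf MSC:} 35R30, 35L05, 35B60, 58J50, 93B05.

\end{document}
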